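\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corl}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MEAS}{\mathtt{MEASURE}}
\newcommand{\PMP}{\mathtt{MEASURE}_{\mathsf{pmp}}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Measurable solvability of LCL problems on free groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
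\maketitle

\begin{abstract}
We prove that no algorithm decides whether a locally checkable labeling (LCL) problem on a nonabelian free group has a measurable solution on every free action. The same is true if only measure-preserving actions are considered. We also show that these two notions of solvability differ for every finitely generated group containing $\F_2$, which answers a question of Berlow, Bernshteyn, Lyons, and Weilacher. Both results come from a new dichotomy for ergodic actions of free groups, which allows an action to force an arbitrary input on an LCL problem.
\end{abstract}

\section{Introduction}

\subsection{Measurable solutions to LCL problems}

Colorings, matchings, orientations and tilings are all specified by finitely many local rules. Descriptive combinatorics asks when such rules can be obeyed on all orbits of a group action at once by a labeling with some regularity. This paper is about the case where the labeling must be measurable. We use the framework of Berlow, Bernshteyn, Lyons, and Weilacher \cite{BBLW}; the terminology goes back to Naor and Stockmeyer \cite{NS}.

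\begin{definition}[LCL problems and measurable classes]
An \emph{LCL problem} on a finitely generated group $\G$ is a triple $\Pi=(W,\Lambda,\mathcal A)$, where $W\subseteq\G$ and $\Lambda$ are finite and $\mathcal A\subseteq\Lambda^W$. A \emph{solution} on an action $\G\curvearrowright X$ is a map $f\colon X\to\Lambda$ with $(f(wx))_{w\in W}\in\mathcal A$ for every $x\in X$.
\begin{itemize}
\item $\Pi\in\MEAS(\G)$ if $\Pi$ has a $\mu$-measurable solution on every free Borel action of $\G$ on a standard probability space $(X,\mu)$.
\item $\Pi\in\PMP(\G)$ if this holds whenever the action also preserves $\mu$, that is, is \emph{pmp}.
\end{itemize}
\end{definition}

Borel, Baire-measurable and continuous solutions give rise to similar classes. For $\Z$, all of them coincide and are decidable \cite{GR}. For $\Z^2$, some of them are separated in \cite{BBLW}, and it is already undecidable whether a problem has any solution at all \cite{Berger}.

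The free groups $\F_n$, $n\geq2$, lie between these extremes. Their Cayley graphs are trees, so there is no grid on which to draw a computation. The existence of a solution is decidable \cite{ABJ}, and Baire-measurable solvability has a finite combinatorial characterization, due to Brandt, Chang, Greb\'ik, Grunau, Rozho\v n, and Vidny\'anszky \cite{trees}. One would like such a characterization of measurable solvability too. Our first result says that there is none.

\begin{theorem}\label{theo:undec}
Fix $n\geq2$. There is an algorithm that assigns to each Turing machine $M$ an LCL problem $\Pi_M$ on $\F_n$ such that:
\begin{itemize}
\item if $M$ runs forever, then $\Pi_M\in\MEAS(\F_n)$;
\item if $M$ halts, then $\Pi_M\notin\PMP(\F_n)$.
\end{itemize}
In particular, both $\MEAS(\F_n)$ and $\PMP(\F_n)$ are undecidable.
\end{theorem}

At the opposite end of the hierarchy, solvability on trees by a constant-time distributed algorithm was recently shown to be undecidable \cite{const}. That result concerns rules of bounded radius, and we do not use it.

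\subsection{Does it matter whether the measure is invariant?}

Theorems in measurable combinatorics are often proved first for pmp actions, where one can count, and only later for arbitrary measures. The measurable Vizing theorem is an example \cite{GP,Grebik}; see \cite{BBW} for recent work on matchings. For graphs of unbounded degree, unfriendly colorings are known to be sensitive to invariance \cite{CT,PG}.

The last question of \cite[\S6.2]{BBLW} asks whether invariance can ever matter for an LCL problem on a group. The answer was known there only for virtually cyclic groups, where it does not. We show that it can.

\begin{theorem}\label{theo:sep}
If a finitely generated group $\G$ contains $\F_2$, then $\MEAS(\G)\subsetneq\PMP(\G)$.
\end{theorem}

\subsection{A dichotomy and the elimination of inputs}

An LCL problem has no input, so it seems that the action has no way to dictate what a solution looks like. The next theorem provides such a way. By an \emph{ergodic} action we mean one whose measure is quasi-invariant and ergodic.

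\begin{theorem}\label{theo:dich}
For every $n\geq2$, there are LCL problems $\Pi_0$ and $\Pi_1$ on $\F_n$ such that:
\begin{enumerate}
\item every free ergodic action of $\F_n$ has a measurable solution to $\Pi_0$ or to $\Pi_1$;
\item for each $e\in\{0,1\}$, some free ergodic pmp action $Y_e$ has no measurable solution to $\Pi_{1-e}$.
\end{enumerate}
\end{theorem}

In \cite[\S6.2]{BBLW} it is asked whether one generically ergodic action of $\Z^n$ can witness the failure of every problem that is not Baire-measurably solvable. Theorem~\ref{theo:dich} immediately settles the analogous question for measure on free groups.

\begin{corl}
For $n\geq2$, every free ergodic action of $\F_n$ measurably solves some LCL problem outside $\PMP(\F_n)$. Hence no such action is universal for $\MEAS(\F_n)$ or for $\PMP(\F_n)$.
\end{corl}

Now consider the problem ``on each orbit, choose $e$ and solve $\Pi_e$.'' It can be solved on every action, but on $Y_e$ the choice of $e$ is forced. Thus an action can write one bit on each orbit of a free factor. This lets us simulate arbitrary inputs.

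\begin{definition}[Problems with inputs]
An \emph{LCL problem with inputs} in a finite set $I$ is given by $W$, $\Lambda$ and $\mathcal A\subseteq(I\times\Lambda)^W$. For an \emph{input} $\iota\colon X\to I$, a solution is a map $f\colon X\to\Lambda$ such that $(\iota(wx),f(wx))_{w\in W}\in\mathcal A$ for almost every $x$. The problem is in $\MEAS$ (resp.\ $\PMP$) if it has a measurable solution for every Borel input on every free action with a quasi-invariant (resp.\ invariant) probability measure.
\end{definition}

\begin{theorem}\label{theo:inputs}
Let $\Theta$ be an LCL problem on a finitely generated group $K$ with inputs in $\{0,1\}^k$. From $\Theta$ one can compute an LCL problem $\Theta^*$ without inputs on $K*\F_{2k}$ such that
\[
\Theta\in\MEAS(K)\iff\Theta^*\in\MEAS(K*\F_{2k}),
\]
and the same equivalence holds for $\PMP$.
\end{theorem}

\subsection{Overview of the paper}

In \S\ref{sec:prelim} we show how local rules can force an event to happen somewhere on each orbit. In \S\ref{sec:flows} we prove Theorem~\ref{theo:dich} by sorting ergodic actions according to their invariant means. Theorem~\ref{theo:inputs} is proved in \S\ref{sec:inputs}, and Theorem~\ref{theo:sep} in \S\ref{sec:sep}. In \S\ref{sec:undec} we prove Theorem~\ref{theo:undec}. There the input claims to be a run of a counter machine, and a solution must refute the claim. A finite automaton cannot compare two unbounded counters, but a bounded flow can, by comparing the measures of two sets.

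Several ingredients are adapted from earlier work. Using a proper $2$-coloring to make an event unavoidable is an idea from \cite{BBLW}. Lemma~\ref{lem:expander} is the augmenting path argument of Lyons and Nazarov \cite{LN}, in a form close to Thornton's \cite{Thornton}. Lemma~\ref{lem:round} uses the standard digit-by-digit rounding of flows. Lemma~\ref{lem:generic} adapts Kun's method of destroying circulations by approximate potentials \cite{Kun}. Lemma~\ref{lem:twist} plays the role of T\"ornquist's theorem on free products of actions \cite{Tornquist}.

\section{Forcing an event to occur}\label{sec:prelim}

\subsection{Conventions}

Unless stated otherwise, actions are free and Borel, measures are quasi-invariant, and sets and functions are Borel. We ignore null sets. This does not change the classes defined above. Indeed, any $\mu$ is dominated by the quasi-invariant measure $\sum_i2^{-i}\gamma_i\mu$, where $\G=\{\gamma_1,\gamma_2,\dots\}$. Also, a solution without inputs that is valid almost everywhere can be repaired on an invariant null set by copying it from one good orbit.

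We use basic facts about countable Borel equivalence relations and Borel colorings of locally finite graphs without comment \cite{KM}. Local rules are described in words; sets and finite-valued functions mentioned in a rule are part of the label.

\begin{lemma}\label{lem:ergodic}
A problem with inputs that is solvable for every input on every ergodic action of $\G$ belongs to $\MEAS(\G)$.
\end{lemma}

\begin{proof}
Let $x\mapsto\mu_x$ be the ergodic decomposition of $\mu$ \cite{GS}. Fix a countable family of maps $X\to\Lambda$ that is dense in measure for every Borel probability measure. Consider the pairs $(\nu,(f_k))$ where $(f_k)$ is a sequence from this family that converges $\nu$-almost everywhere to a solution. They form a Borel set, and every component $\nu$ occurs in such a pair. By the Jankov--von Neumann theorem \cite[Thm.~18.1]{Kechris}, we can choose $(f_k^\nu)$ measurably in $\nu$. Then $x\mapsto\lim_kf_k^{\mu_x}(x)$ is a solution.
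\end{proof}

An LCL problem on a subgroup of $\G$ is also an LCL problem on $\G$.

\begin{lemma}\label{lem:subgroup}
Let $\Pi$ be an LCL problem on a finitely generated subgroup $H\leq\G$. Then $\Pi\in\MEAS(H)$ if and only if $\Pi\in\MEAS(\G)$. Moreover, $\Pi\in\PMP(H)$ implies $\Pi\in\PMP(\G)$, and the converse holds if $H$ has finite index.
\end{lemma}

\begin{proof}
The forward implications follow by restricting actions to $H$. Conversely, an $H$-action $X$ is an $H$-invariant subset of positive measure in the induced $\G$-action. The induced action is free, and it can be made pmp if $X$ is pmp and the index is finite.
\end{proof}

Let a free group with basis $S$ act on $X$, and join each $x$ to $sx$ for $s\in S^\pm=S\cup S^{-1}$. A \emph{flow} is a family of functions $\phi_s\colon X\to\R$, $s\in S^\pm$, with $\phi_{s^{-1}}(sx)=-\phi_s(x)$. Its \emph{divergence} is
\[
\dv\phi=\sum_{s\in S^\pm}\phi_s=\sum_{s\in S}\big(\phi_s-\phi_s\circ s^{-1}\big).
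\]
If $\phi$ is bounded, then $m(\dv\phi)=0$ for every invariant mean $m$ on $L^\infty(X,\mu)$. In particular, $\int\dv\phi\,d\mu=0$ in a pmp action. A flow with zero divergence is a \emph{circulation}.

\subsection{Sparse complete sections}

\begin{lemma}\label{lem:select}
Let $E$ be a countable Borel equivalence relation and $\mathcal G$ a Borel graph on a standard probability space $(X,\mu)$. Suppose that $X$ is partitioned into $\mathcal G$-independent sets $X_n$, $n\in\N$, and that each point has finitely many neighbors in each $X_n$. Then there are a $\mathcal G$-independent set $D$ and an $E$-invariant set $Z$ such that $E|_Z$ is smooth and $Z\cup[D]_E$ is conull.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the classes that meet some $X_n$ in a finite nonempty set. Then $E|_Z$ is smooth. By the marker lemma, $X_n\setminus Z$ has subsets $M_{n,0}\supseteq M_{n,1}\supseteq\cdots$ with empty intersection, each with the same $E$-saturation as $X_n\setminus Z$. Write $N(A)$ for the set of points with a neighbor in $A$. By the finiteness assumption, $N(M_{n,j})$ decreases to $\varnothing$ as $j\to\infty$.

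Fix a countable group of Borel automorphisms generating $E$, and a sequence $(n_k)$ that lists every natural number infinitely often. Recursively choose $M_k=M_{n_k,j_k}$ and then a finite subset $F_k$ of the group so that
\[
\mu\big(F_iN(M_k)\big)<2^{-k}\ \text{ for all }i<k,\qquad
\mu\big([X_{n_k}\setminus Z]_E\setminus F_kM_k\big)<2^{-k}.
\]
The set $D=\bigcup_k\big(M_k\setminus\bigcup_{l>k}N(M_l)\big)$ is independent. Its saturation contains $F_kM_k\setminus\bigcup_{l>k}F_kN(M_l)$, so it covers $[X_{n_k}\setminus Z]_E$ up to measure $2^{1-k}$. Since each $n$ is listed infinitely often, the lemma follows.
\end{proof}

Suppose $E$ is generated by an aperiodic automorphism $t$. Then, for $D$ as in the lemma, there is a function $c\colon X\to\{0,1\}$ satisfying
\begin{equation}\label{eq:two}
c(tx)\neq c(x)\quad\text{whenever }x\notin D.
\end{equation}
Indeed, the orbits in $Z$ can be properly $2$-colored. Deleting the edges $\{x,tx\}$ with $x\in D$ breaks almost every other orbit into finite paths and rays. In the other direction, if $t$ is pmp and $t^2$ is ergodic, then \eqref{eq:two} forces $\mu(D)>0$. Otherwise $c^{-1}(0)$ would be a $t^2$-invariant set of measure $1/2$.

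\subsection{Flags}

\begin{definition}[Flagged problems]
A \emph{flagged problem} is an LCL problem, possibly with inputs, together with finitely many subsets of $\mathcal A$, called \emph{flags}. It is \emph{solvable} on an ergodic action if it has a solution in which each flag occurs on a set of positive measure.
\end{definition}

\begin{lemma}\label{lem:flags}
Let $\Phi_1,\dots,\Phi_r$ be flagged problems with a common input alphabet on a free group $\G$, and let $a$ be a basis element. One can compute an LCL problem $(\Phi_1\vee\dots\vee\Phi_r)^+$ with the same inputs and the following properties.
\begin{enumerate}
\item It is solvable on every ergodic action with input on which some $\Phi_i$ is solvable.
\item If it is solvable on a pmp action with input, and $a^2$ is ergodic, then some $\Phi_i$ is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
A solution to the new problem consists of an index $i$, constant along edges, a labeling that obeys the rules of $\Phi_i$, and a certificate for each flag of $\Phi_i$. Let $F$ be the set where the flag occurs. Its certificate is a set $D$, a function $c$ satisfying \eqref{eq:two} with $t=a$, and a flow $\phi$ with values in $\{-1,0,1\}$ such that $\dv\phi=-\one_D$ outside $F$.

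For (2), the index is constant by ergodicity. If $F$ were null, integrating $\dv\phi$ would give $\mu(D)=0$, which is impossible.

For (1), the set $F$ meets almost every orbit. Let each $x\notin F$ point to a neighbor that is closer to $F$, and let $\rho(x)\in F$ be the point where these pointers lead. Join distinct points with the same value of $\rho$, and let $X_\gamma=\{x:x=\gamma\rho(x)\}$ for $\gamma\in\G$. Each fiber of $\rho$ meets each $X_\gamma$ at most once. So Lemma~\ref{lem:select}, applied to the orbit relation of $a$, gives $D$ and $c$ satisfying \eqref{eq:two}, with at most one point of $D$ in each fiber. For each $x\in D$, send a unit of flow from $\rho(x)$ to $x$ along the path of pointers. These paths are disjoint.
\end{proof}

\section{Flows and the dichotomy}\label{sec:flows}

Throughout this section, $\F_n$ has basis $S\ni a$, and $d=2n\geq4$.

\subsection{Flows in expanders}

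For a pmp action, put
\[
|\partial A|=\sum_{s\in S^\pm}\mu\{x\in A: sx\notin A\},\qquad
h=\inf\Big\{\frac{|\partial A|}{\mu(A)}:0<\mu(A)\leq\tfrac12\Big\}.
\]
The action is an \emph{expander} if $h>0$. Note that $\int_A\dv\phi\,d\mu$ is the total flow on the edges leaving $A$.

\begin{lemma}\label{lem:expander}
Consider an expander, an integer $\kappa\geq1$, and a bounded function $g\colon X\to\Z$ such that $|\int_Ag\,d\mu|\leq\frac\kappa2|\partial A|$ for all $A$. There is an integer flow $\phi$ with $|\phi|\leq\kappa$ and $\dv\phi=g$. For a fixed action and a fixed bound on $|g|$, we can make $\|\phi\|_1\to0$ as $\|g\|_1\to0$.
\end{lemma}

\begin{proof}
Start with $\phi=0$, and always write $r=g-\dv\phi$. Call a directed edge \emph{open} if its flow is less than $\kappa$. An \emph{augmentation} adds a unit of flow along a path of open edges from $\{r>0\}$ to $\{r<0\}$. It lowers $|r|$ at both ends and changes $r$ nowhere else.

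At stage $j\geq1$, color the paths of length at most $2j$ with finitely many colors so that paths of one color are disjoint. Run through the colors infinitely often, augmenting whenever possible. Each point is an end of at most $\|g\|_\infty$ augmentations, so each edge changes finitely often. The stage therefore has a limit, in which no augmentation of length at most $2j$ remains.

At that moment, let $P_i$ be the set of points reachable from $\{r>0\}$ along at most $i$ open edges. Let $N_i$ be the set of points from which $\{r<0\}$ is reachable in this way. Since $P_j\cap N_j=\varnothing$, by symmetry we may assume $\mu(P_j)\leq1/2$. For $i<j$ we have $r\geq0$ on $P_i$, so the flow leaving $P_i$ is at most $\frac\kappa2|\partial P_i|$. If the open edges leaving $P_i$ have measure $\sigma$, then this flow is at least $\kappa(|\partial P_i|-\sigma)-\kappa\sigma$. Hence $\sigma\geq|\partial P_i|/4$, and
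\[
\mu(P_{i+1})\geq\mu(P_i)+\sigma/d\geq\big(1+\tfrac h{4d}\big)\mu(P_i).
\]
Put $\theta=(1+\frac h{4d})^{-1}$. Then $\mu\{r>0\}\leq\theta^j$. Since $\int r\,d\mu=0$, we get $\|r\|_1\leq2\|g\|_\infty\theta^j$.

So for $j\geq0$, stage $j+1$ changes $\phi$ by at most $(2j+2)\min(\|g\|_1,\,2\|g\|_\infty\theta^j)$ in $L^1$. These bounds are summable, and the limit flow is as required. Their sum tends to $0$ with $\|g\|_1$.
\end{proof}

A set is \emph{$R$-separated} if its distinct points are at graph distance greater than $R$.

\begin{corl}\label{corl:compare}
For each expander there is $R$ with the following property. If $g\colon X\to\Z$ has $R$-separated support, $|g|\leq2$, and $\int g\,d\mu<0$, then there is an integer flow with $|\phi|\leq8$ and $\dv\phi\geq g$.
\end{corl}

\begin{proof}
Choose $R$ even and so large that balls of radius $R/2$ have at least $1/h$ points. The measure is atomless, so by setting $g$ to $0$ on part of $\{g<0\}$ we may arrange that $\int g\,d\mu=0$. Let $B$ be the support of $g$, and suppose $\mu(A)\leq1/2$. The balls of radius $R/2$ around the points of $A\cap B$ are disjoint. Each of them lies in $A$ or contains an edge leaving $A$. Thus
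\[
\mu(A\cap B)\leq h\mu(A)+|\partial A|\leq2|\partial A|,
\]
and $|\int_Ag\,d\mu|\leq4|\partial A|$. Passing to complements gives this for all $A$. Apply Lemma~\ref{lem:expander} with $\kappa=8$.
\end{proof}

\subsection{Flows to infinity}

Put $C=2d(d+3)+4$. The point of the next lemma is that $C$ does not depend on the action.

\begin{lemma}\label{lem:round}
If there is no invariant mean on $L^\infty(X,\mu)$, then there is an integer flow with $|\phi|\leq C$ whose divergence is nonnegative and not almost everywhere zero.
\end{lemma}

\begin{proof}
There is no nonzero invariant bounded functional on $L^\infty$, since its absolute value would give an invariant mean. By the Hahn--Banach theorem, the divergences of bounded flows are norm dense in $L^\infty$. So there is a flow $\psi$ with $1\leq\dv\psi\leq2$ that takes finitely many values, all dyadic. Let $N$ be a power of $2$ with $(d+3)|\psi|\leq N$.

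Partition $X$ into connected \emph{cells} of size between $N$ and $dN$. To do this, take a maximal disjoint family of connected $N$-element sets, and attach the remaining points along shortest paths. Then split each resulting finite tree with more than $dN$ points, by repeatedly removing a minimal rooted subtree with at least $N$ points. Choose a \emph{root} in each cell.

The total divergence of $\frac{d+3}N\psi$ on each cell lies between $d+3$ and $2d(d+3)$. Move it to the root along the edges of the cell. This gives a flow $\phi$ with values in some $2^{-k}\Z$ such that $|\phi|\leq2d(d+3)+1$. Its divergence is at least $d+3$ at the roots and zero elsewhere.

We remove the binary digits of $\phi$ one at a time, for $j=k,\dots,1$. Suppose $\phi$ takes values in $2^{-j}\Z$, and consider the edges that carry odd multiples of $2^{-j}$. Each non-root meets an even number of them. Pair them up at each non-root, and call each pair a \emph{passage}. This decomposes the edges into finite paths, rays and lines, with all ends at roots.

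Apply Lemma~\ref{lem:select} to the passages that lie on lines. Here $E$ is the relation of lying on the same line, and $\mathcal G$ joins passages in the same cell. After cutting at most one passage in each cell, we are left with finite paths, rays and a smooth family of lines. Orient all of these in a Borel way, and add $2^{-j}$ along each. Now $\phi$ takes values in $2^{1-j}\Z$. The divergence at a cut has become $0$ or $\pm2^{1-j}$; move it to the root of its cell.

This step keeps the divergence zero away from the roots. It changes the flow on each edge by at most $3\cdot2^{-j}$, and the divergence at each root by at most $(d+2)2^{-j}$. Summing over $j$, the final integer flow is bounded by $C$ and has divergence at least $1$ at every root.
\end{proof}

\subsection{Three kinds of ergodic actions}

Fix a free subgroup of $\F_n$ of rank $32$, and let $V$ consist of a basis of this subgroup and its inverses. A \emph{core} is a set $A$ of positive measure such that each $x\in A$ satisfies $vx\in A$ for at least $32$ of the $64$ elements $v\in V$.

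\begin{lemma}\label{lem:bernoulli}
The Bernoulli shift of $\F_n$ does not have three disjoint cores.
\end{lemma}

\begin{proof}
On functions of mean zero, the Koopman representation of the subgroup is a multiple of the regular representation. So averaging over $V$ has norm $\lambda=\sqrt{63}/32<1/4$ there \cite{Kesten}. A core of measure $\alpha$ satisfies $\alpha/2\leq\alpha^2+\lambda\alpha(1-\alpha)$, which forces $\alpha>1/3$.
\end{proof}

\begin{prop}\label{prop:tri}
Every ergodic action of $\F_n$ satisfies at least one of the following:
\begin{enumerate}
\item[(A)] it is an expander for some equivalent invariant probability measure;
\item[(B)] it has three disjoint cores;
\item[(C)] it has an integer flow with $|\phi|\leq C$ whose divergence is nonnegative and not almost everywhere zero.
\end{enumerate}
\end{prop}

\begin{proof}
If there is no invariant mean, Lemma~\ref{lem:round} gives (C).

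Suppose that invariant means exist and all of them are countably additive. By ergodicity there is exactly one, and it is a probability measure equivalent to $\mu$. An ergodic pmp action with a unique invariant mean has spectral gap \cite{Rosenblatt,Schmidt}. This gives (A).

In the remaining case, some invariant mean is not countably additive. Its purely finitely additive part is invariant too, and we normalize it to a mean $m$. There are sets of $m$-measure $1$ and arbitrarily small $\mu$-measure \cite{YH}. By Day's convexity argument, each set of $m$-measure $1$ supports probability densities that are as close to invariant as we like. Here closeness is measured in $L^1$ under push-forward by the generators.

Recursively choose $A_k$ with $m(A_k)=1$ and $\int_{A_k}f_j\,d\mu<2^{-k}$ for all $j<k$, and then a $\frac1k$-invariant probability density $f_k$ supported on $A_k$. The sets $B_k=A_k\setminus\bigcup_{l>k}A_l$ are disjoint, and $\int_{B_k}f_k\,d\mu\to1$. For $i=0,1,2$, a weak${}^*$ cluster point of $(f_{3k+i})_k$ is an invariant mean concentrated on $\bigcup_kB_{3k+i}$. So (B) follows once we show that a set $U$ carrying an invariant mean $m'$ contains a core.

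Put $U_0=U$. Let $U_{j+1}$ consist of the points $x\in U_j$ with $vx\in U_j$ for at least $32$ elements $v\in V$. If $\bigcap_jU_j$ has positive measure, it is a core. Otherwise $\tau(x)=\min\{j:x\notin U_j\}$ is finite almost everywhere, and
\[
\phi_v(x)=\operatorname{sign}\big(\tau(x)-\tau(vx)\big),\qquad v\in V,
\]
is a bounded flow for the subgroup. For $x\in U$, at least $33$ of these values equal $1$. So $\dv\phi\geq2$ on $U$, contrary to $m'(\dv\phi)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:dich}}

\begin{lemma}\label{lem:generic}
There is a free pmp action of $\F_n$ in which $a^2$ is ergodic and $\phi_a$ is constant for every bounded circulation $\phi$.
\end{lemma}

\begin{proof}
Give the space of pmp actions of $\F_n$ on $X=[0,1]$ the weak topology. The generic action is free modulo a null set, and $a$ acts by a weakly mixing transformation \cite{Global}.

Let $B$ and $B'$ be distinct dyadic intervals of equal length. Put $\psi_a=\one_B-\one_{B'}$, and $\psi_s=0$ for the other $s\in S$. For $\epsilon>0$, consider the actions for which some bounded function $p$ satisfies
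\begin{equation}\label{eq:potential}
\|p\circ s-p-\psi_s\|_1<\epsilon\quad\text{for all }s\in S.
\end{equation}
They form an open set. To see that it is dense, fix an action and a finite partition $\mathcal P$ in which $B$ and $B'$ are unions of cells. On $X\times\{1,\dots,N\}$, put
\[
s(x,i)=(sx,\ i+\psi_s(x))
\]
whenever the right side is defined. It remains to define $a$ on $B\times\{N\}$ and $B'\times\{1\}$. Map these sets onto $aB'\times\{N\}$ and $aB\times\{1\}$, respectively, by measure-preserving bijections.

This is a pmp action, and $p(x,i)=i$ satisfies \eqref{eq:potential} when $N>1/\epsilon$. On the first coordinate, each $s\in S$ acts as before, except on a set of measure at most $1/N$. Transport the new action to $X$ by an isomorphism taking $P\times\{1,\dots,N\}$ to $P$ for each $P\in\mathcal P$. Then each number $\mu(sP\cap P')$ has changed by at most $1/N$. This proves density.

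So the generic action satisfies \eqref{eq:potential} for all $B$, $B'$ and $\epsilon$. If $\phi$ is a bounded circulation, then for bounded $p$ we have
\[
\sum_{s\in S}\int\phi_s\cdot(p\circ s-p)\,d\mu=-\int p\,\dv\phi\,d\mu=0.
\]
Letting $\epsilon\to0$ gives $\int_B\phi_a\,d\mu=\int_{B'}\phi_a\,d\mu$ for all $B$ and $B'$. Hence $\phi_a$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dich}]
Define three flagged problems.
\begin{itemize}
\item $\Phi_A$ asks for an integer circulation with $|\phi|\leq3$. Its flag occurs at $x$ if $\phi_a(x)\neq\phi_a(sx)$ for some $s\in S$.
\item $\Phi_B$ asks for three disjoint sets that satisfy the neighbor condition of a core. Membership in each set is a flag.
\item $\Phi_C$ asks for an integer flow with $|\phi|\leq C$ and $\dv\phi\geq0$. Its flag is $\dv\phi>0$.
\end{itemize}
Let $\Pi_0=\Phi_A^+$ and $\Pi_1=(\Phi_B\vee\Phi_C)^+$.

For (1), by Proposition~\ref{prop:tri} and Lemma~\ref{lem:flags} it suffices to solve $\Phi_A$ on an expander. Rokhlin's lemma gives sets $U$ with $\frac13\leq\mu(U)\leq\frac23$ and $\mu(U\triangle aU)$ arbitrarily small. Let $\psi$ be the flow with $\psi_a=\one_U$ and $\psi_s=0$ for the other $s\in S$. Then $g=\dv\psi$ satisfies $|g|\leq1$ and $|\int_Ag\,d\mu|\leq|\partial A|$ for all $A$, and $\|g\|_1$ is small.

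Lemma~\ref{lem:expander} gives an integer flow $\phi$ with $|\phi|\leq2$, $\dv\phi=g$ and $\|\phi\|_1<1/3$. The circulation $\psi-\phi$ is bounded by $3$. Its $a$-component agrees with $\one_U$ outside a set of measure less than $1/3$, so it is not constant. By ergodicity, the flag occurs with positive measure.

For (2), let $Y_0$ be the Bernoulli shift and let $Y_1$ be the action from Lemma~\ref{lem:generic}. On $Y_0$, the problem $\Phi_B$ fails by Lemma~\ref{lem:bernoulli}, and $\Phi_C$ fails because divergences have integral zero. On $Y_1$, the problem $\Phi_A$ fails. Since $a^2$ is ergodic in both actions, Lemma~\ref{lem:flags}(2) completes the proof.
\end{proof}

\section{Eliminating inputs: Proof of Theorem~\ref{theo:inputs}}\label{sec:inputs}

We need to combine several actions on one space into a free action of the free product. Taking a product with a Bernoulli shift would not do, since it would make $\Pi_0$ solvable on $Y_1$.

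\begin{lemma}\label{lem:twist}
Let countable groups $\G_1,\dots,\G_k$ each act freely on a standard Borel space $X$. There are a compact metrizable group $G$ and Borel maps $\sigma_i\colon X\to G$ such that
\[
\gamma\cdot(x,g)=\big(\gamma x,\ \sigma_i(\gamma x)\,\sigma_i(x)^{-1}g\big),\qquad\gamma\in\G_i,
\]
defines a free action of $\G_1*\dots*\G_k$ on $X\times G$.
\end{lemma}

\begin{proof}
Let $G$ be the product over $l\in\N$ of the profinite completions of the free groups on the sets $\{0,1\}^l$. Send $z\in\{0,1\}^\N$ to the element $(z|_l)_l$ of $G$. These elements freely generate a free subgroup, since a reduced word in them stays reduced in the $l$-th coordinate for large $l$. Composing with a Borel injection $X\times\{1,\dots,k\}\to\{0,1\}^\N$ gives maps $\sigma_i$ whose values $\sigma_i(x)$ are distinct free generators.

Consider a nontrivial element $\gamma_l\cdots\gamma_1$, where $1\neq\gamma_j\in\G_{i_j}$ and $i_j\neq i_{j+1}$. Put $x_0=x$ and $x_j=\gamma_jx_{j-1}$, so that $x_j\neq x_{j-1}$. The element multiplies the second coordinate by
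\[
\sigma_{i_l}(x_l)\,\sigma_{i_l}(x_{l-1})^{-1}\cdots\sigma_{i_1}(x_1)\,\sigma_{i_1}(x_0)^{-1}.
\]
This is a nonempty reduced word, so it is not the identity.
\end{proof}

For each $i$, the sets $\{(x,\sigma_i(x)g):x\in X\}$, $g\in G$, partition $X\times G$ into $\G_i$-invariant copies of $X$. We call them the \emph{$\G_i$-slices}. For a measure $\mu$ on $X$, the product of $\mu$ with Haar measure is the average of the copies of $\mu$ on these slices. So Fubini's theorem applies to the slices of each factor. If every $\G_i$ preserves $\mu$, or its measure class, then the free product does the same for the product measure.

\begin{proof}[Proof of Theorem~\ref{theo:inputs}]
Write $\F_{2k}=H_1*\dots*H_k$ with $H_j\cong\F_2$, and take $\Pi_0,\Pi_1,Y_0,Y_1$ from Theorem~\ref{theo:dich} for $n=2$. A solution to $\Theta^*$ consists of:
\begin{itemize}
\item for each $j$, an $H_j$-invariant function $e_j\colon X\to\{0,1\}$, together with a solution to $\Pi_{e_j}$ on each $H_j$-orbit;
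\item a solution to $\Theta$ for the $K$-action with input $(e_1,\dots,e_k)$.
\end{itemize}
By Theorem~\ref{theo:dich}(1) and Lemma~\ref{lem:ergodic}, the first item can be supplied on every action. So if $\Theta$ is in $\MEAS$ or in $\PMP$, then so is $\Theta^*$.

Conversely, suppose $\Theta$ has no solution on a $K$-action $(X,\mu)$ with input $\iota=(\iota_1,\dots,\iota_k)$. Multiply $X$ by $[0,1]$ with the trivial action. By Fubini's theorem there is still no solution. Now $\mu$ is atomless, and each set $X_{j,e}=\iota_j^{-1}(e)$ is empty or uncountable.

If $X_{j,e}$ has positive measure, then after normalization it is Borel isomorphic to $Y_e$ as a probability space \cite[Thm.~17.41]{Kechris}. Let $H_j$ act on it through this isomorphism. If $X_{j,e}$ is null, let $H_j$ act on it by any free Borel action. Each $H_j$ now acts freely on $X$ and preserves $\mu$. Lemma~\ref{lem:twist} gives a free action of $K*H_1*\dots*H_k$ on $X\times G$, which is pmp if the $K$-action was.

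Suppose $\Theta^*$ has a solution there, and let $X_{j,e}$ have positive measure. In almost every $H_j$-slice, the function $e_j$ is constant on $X_{j,e}$ by ergodicity. Its value must be $e$, since $\Pi_{1-e}$ has no solution on $Y_e$. Therefore $e_j(x,g)=\iota_j(x)$ almost everywhere. It follows that almost every $K$-slice carries a solution to $\Theta$ with input $\iota$, a contradiction.
\end{proof}

\section{Invariant measures: Proof of Theorem~\ref{theo:sep}}\label{sec:sep}

Let $K$ be free on $t,u,v$. Given an input $\iota\colon X\to\{0,1\}$, call $ux$ a \emph{child} of $x$ if $\iota(ux)=0$, and call $vx$ a \emph{child} of $x$ if $\iota(vx)=1$. Every point has exactly one parent and at most two children. The problem $\Theta$ asks for sets $D,T\subseteq X$ and a function $c\colon X\to\{0,1\}$ such that:
\begin{enumerate}
\item[(T1)] $c(tx)\neq c(x)$ whenever $x\notin D$;
\item[(T2)] every child of a point of $T$ is in $T$;
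\item[(T3)] if $x\in D$ has two children, then at least one of them is in $T$;
\item[(T4)] $D\cap T=\varnothing$.
\end{enumerate}

\begin{prop}\label{prop:yes}
$\Theta\in\PMP(K)$.
\end{prop}

\begin{proof}
Let $J$ be the set of points with infinitely many descendants. Each point of $J$ has its parent in $J$ and at least one child in $J$. By invariance of the measure, almost every point of $J$ has exactly one child in $J$. So almost every $x$ with two children has a child outside $J$. Choose such a child, and let $Q(x)$ be the finite set consisting of it and its descendants. If $x$ has fewer than two children, put $Q(x)=\varnothing$.

Join $x$ to every point of $Q(x)$, and let $X_n=\{x:|Q(x)|=n\}$. If $y\in Q(x)$, then $Q(y)\subsetneq Q(x)$, so each $X_n$ is independent. If $y\in Q(x)\cap Q(x')$ with $x\neq x'$, then one of $x$ and $x'$ is an ancestor of the other, say $x'$ of $x$. In that case $x\in Q(x')$. Hence each $X_n$ contains at most one point $x$ with $y\in Q(x)$, and every point has finitely many neighbors in each $X_n$.

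Lemma~\ref{lem:select}, applied to the orbit relation of $t$, gives an independent set $D$ and a function $c$ satisfying (T1). Take $T=\bigcup_{x\in D}Q(x)$.
\end{proof}

\begin{prop}\label{prop:no}
$\Theta\notin\MEAS(K)$.
\end{prop}

\begin{proof}
Let $B$ be the set of infinite reduced words in $u^{\pm1},v^{\pm1}$ that are not eventually periodic. The group $\langle u,v\rangle$ acts freely on $B$ by left multiplication. Let $P\subseteq B$ consist of the words in $u$ and $v$ alone, and let $\nu$ be the fair coin measure on $P$. Put $\iota(x)=1$ if $x$ begins with $v$, and $\iota(x)=0$ otherwise. Then every $x\in P$ has the two children $ux,vx\in P$.

Let $t$ be an aperiodic Borel automorphism of $B$ that preserves $P$ and $\nu$, with $t^2$ ergodic for $\nu$. Apply Lemma~\ref{lem:twist} to $\langle t\rangle$ and $\langle u,v\rangle$, and pull the input back to $B\times G$. Give this space a quasi-invariant measure that dominates the product of $\nu$ with Haar measure.

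Suppose $(D,T,c)$ is a solution. By (T1), the set $D$ has positive $\nu$-measure in almost every $\langle t\rangle$-slice. Applying Fubini's theorem twice, we find a $\langle u,v\rangle$-slice in which $D$ has positive $\nu$-measure and the rules hold $\nu$-almost everywhere. Identify this slice with $B$.

By (T3), $\nu(T)>0$. By (T2), the set $T\cap P$ contains its own preimage under the one-sided shift, up to a null set. The shift is ergodic and preserves $\nu$, so $\nu(T)=1$. This contradicts (T4).
\end{proof}

By Theorem~\ref{theo:inputs}, the problem $\Theta^*$ lies in $\PMP(\F_5)\setminus\MEAS(\F_5)$. Every group containing $\F_2$ contains $\F_5$, so Theorem~\ref{theo:sep} follows from Lemma~\ref{lem:subgroup}.

\section{Counter machines: Proof of Theorem~\ref{theo:undec}}\label{sec:undec}

\subsection{The problem associated with a machine}

A \emph{two-counter machine} has a finite set of states $Q$, an initial state $q_0$, and two counters with values in $\N$. Its state and the information of which counters are zero determine the next state and the increments $\delta_1,\delta_2\in\{-1,0,1\}$. A zero counter is never decremented. The machine \emph{returns} if its run from $(q_0,0,0)$ visits that configuration again.

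From a Turing machine one can compute a two-counter machine that returns exactly when the Turing machine halts. Indeed, take Minsky's simulation \cite{Minsky} with a fresh initial state. Upon halting, empty the counters and go back to that state. Fix such a two-counter machine.

Let $\G_0=K*L$, where $K$ is free on $s,t_1,t_2$ and $L$ is free on $a,b$. In this section, cores, flows and separation refer to the action of $L$. The input at $x$ consists of $q(x)\in Q\cup\{*\}$ and two \emph{marks} $m_1(x),m_2(x)\in\{0,1\}$. Put
\[
\ell_i(x)=\min\{k\geq0:m_i(t_i^kx)=1\}\in\N\cup\{\infty\}.
\]
A point with $q(x)\in Q$ represents the configuration $(q(x),\ell_1(x),\ell_2(x))$, and $sx$ is meant to represent the next one. Since $\ell_i(x)=0$ exactly when $m_i(x)=1$, the input at $x$ determines the next state $q'(x)$ and the increments $\delta_i(x)$. Call $x$ \emph{initial} if it represents $(q_0,0,0)$.

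For a set $U$ and $i\in\{1,2\}$, consider the following local rule for a function $\alpha\colon X\to\{0,1\}$:
\begin{equation}\label{eq:segment}
\alpha(x)=\one_U(x)+\alpha(t_i^{-1}x)\big(1-m_i(t_i^{-1}x)\big).
\end{equation}
If the segments $\{x,t_ix,\dots,t_i^{\ell_i(x)}x\}$ for $x\in U$ are finite and disjoint, then the indicator of their union satisfies \eqref{eq:segment}. Conversely, suppose the action is pmp and the marks $m_i$ have bounded gaps along the $t_i$-orbits. Then any $\alpha$ satisfying \eqref{eq:segment} counts the segments through each point, so
\begin{equation}\label{eq:mass}
\int\alpha\,d\mu=\int_U(\ell_i+1)\,d\mu.
\end{equation}

We now list finitely many flagged problems. Each expresses an objection to the input or to the action.
\begin{enumerate}
\item[(O1)] No point is initial. There are no flags.
\item[(O2)] There are no rules. The flag occurs at $x$ if $q(x)\in Q$ and $q(sx)\neq q'(x)$.
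\item[(O3)] For $i=1$ or $i=2$, give a $t_i$-invariant set on which $m_i=0$. The flag is membership in this set.
\item[(O4)] Give an $L$-invariant set $U$. The flag occurs at $x\in U$ if $\gamma x\notin U$ for some $\gamma\in\{s,t_1,t_2\}$.
\item[(O5)] Solve $\Phi_B$ or $\Phi_C$ for the action of $L$.
\item[(O6)] For some $\gamma\in\{s,t_1,t_2\}$ and some sign, give a set $U$ and pass the flow test for $g=\pm(\one_U-\one_{\gamma U})$.
\item[(O7)] For some $i$ and some sign, give a set $U\subseteq q^{-1}(Q)$ and functions $\alpha,\beta\colon X\to\{0,1\}$ satisfying \eqref{eq:segment} for $U$ and for $sU$, respectively. Pass the flow test for $g=\pm(\beta-\alpha-\delta_i\one_U)$.
\end{enumerate}
To \emph{pass the flow test} for $g$ means to give an integer flow with $|\phi|\leq8$ and $\dv\phi\geq g$; the flag is $\dv\phi>g$. In a pmp action, the test can be passed only if $\int g\,d\mu<0$.

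Let $\Theta$ be the LCL problem with inputs that Lemma~\ref{lem:flags} produces from this list, with the distinguished generator $a$.

\subsection{Analysis of the problem}

\begin{prop}\label{prop:returns}
If the machine returns, then $\Theta\notin\PMP(\G_0)$.
\end{prop}

\begin{proof}
We first build a finite $K$-set $\Omega$ with an input. Take one point for each configuration in the cycle through $(q_0,0,0)$, labeled by its state, and let $s$ move along the cycle. For each such point $x$ and each $i$, let $\ell$ be the value of the $i$-th counter. Add $\ell$ new points, and let $t_i$ permute $x$ and these points cyclically. Among them, only $t_i^\ell x$ carries the mark $m_i$. The new points have state $*$, are fixed by $s$ and $t_{3-i}$, and carry the mark $m_{3-i}$. Every $t_i$-cycle in $\Omega$ now contains a mark $m_i$, and the counters are represented correctly.

Let $K$ act on the first coordinate of $\Omega\times[0,1]$, with the uniform measure. Let $L$ act on this space through an isomorphism with its Bernoulli shift. Take the product of the resulting $\G_0$-action with the Bernoulli shift of $\G_0$, and pull the input back. This action is free and pmp, and its restriction to $L$ is a Bernoulli shift.

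Objections (O1)--(O3) fail by construction. Objection (O4) fails since $L$ is ergodic, and (O5) fails as in the proof of Theorem~\ref{theo:dich}. In (O6) we have $\int g\,d\mu=0$. In (O7), equation \eqref{eq:mass} gives
\[
\int g\,d\mu=\pm\int_U\big(\ell_i(sx)-\ell_i(x)-\delta_i(x)\big)\,d\mu(x)=0.
\]
So these two fail as well. Since $a^2$ is ergodic, Lemma~\ref{lem:flags}(2) shows that $\Theta$ has no solution.
\end{proof}

\begin{prop}\label{prop:runs}
If the machine does not return, then $\Theta\in\MEAS(\G_0)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:ergodic} and \ref{lem:flags}(1), it suffices to show that some objection is solvable on each ergodic action with input. If $L$ is not ergodic, then (O4) is solvable. If $L$ is ergodic, then by Proposition~\ref{prop:tri} either (O5) is solvable or $L$ is an expander for an equivalent measure. So assume that $L$ preserves $\mu$ and is an expander, and take $R$ from Corollary~\ref{corl:compare}.

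Let $F\subseteq K$ be finite. Call $U$ \emph{$F$-sparse} if the sets $\gamma U$, $\gamma\in F$, are disjoint and $FU$ is $R$-separated. Every set of positive measure has an $F$-sparse subset of positive measure. To see this, let $B\subseteq L$ be the ball of radius $R$, and choose $U$ so that no two of its points are related by a nontrivial element of the finite set $F^{-1}BF$. Suppose $\lambda\gamma x=\gamma'x'$ with $\lambda\in B$, $\gamma,\gamma'\in F$ and $x,x'\in U$. Then $x=x'$, and $\lambda\gamma=\gamma'$ by freeness. Since $K\cap L=\{1\}$, we get $\lambda=1$ and $\gamma=\gamma'$.

By Corollary~\ref{corl:compare}, the flow test can be passed for any integer-valued $g$ with $|g|\leq2$ and $\int g\,d\mu<0$ that is supported on $FU$ for an $F$-sparse set $U$. The flag then occurs with positive measure, because $\int\dv\phi\,d\mu=0$.

Suppose some $\gamma\in\{s,t_1,t_2\}$ does not preserve $\mu$. Choose a $\{1,\gamma\}$-sparse set $U$ of positive measure on which its Radon--Nikodym derivative is everywhere above $1$ or everywhere below $1$. Then $\mu(\gamma U)\neq\mu(U)$, and (O6) is solvable with one of the two signs. So assume that the whole action is pmp.

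Assume also that (O1)--(O3) are not solvable. Then the initial points have positive measure, and $q(sx)=q'(x)$ for almost every $x\in q^{-1}(Q)$. The set $\{\ell_i=\infty\}$ is forward invariant under $t_i$, hence invariant modulo a null set. So it is null.

Suppose that $\ell_i(sx)=\ell_i(x)+\delta_i(x)$ for both $i$ and almost every $x\in q^{-1}(Q)$. Then the forward $s$-orbit of almost every initial point follows the run of the machine. By Poincar\'e recurrence the machine would return. Therefore, for some $i$, there is a subset of $q^{-1}(Q)$ of positive measure on which
\[
\ell_i(x)=k,\qquad\ell_i(sx)=k',\qquad\delta_i(x)=\delta
\]
are constant, with $k'\neq k+\delta$. Choose an $F$-sparse subset $U$ of positive measure, where
\[
F=\{t_i^j:0\leq j\leq k\}\cup\{t_i^js:0\leq j\leq k'\}.
\]
Let $\alpha$ and $\beta$ be the indicators of $\bigcup_{j\leq k}t_i^jU$ and $\bigcup_{j\leq k'}t_i^jsU$. They satisfy \eqref{eq:segment} for $U$ and $sU$. The function $\beta-\alpha-\delta\one_U$ is bounded by $2$, is supported on $FU$, and has integral $(k'-k-\delta)\mu(U)\neq0$. Hence (O7) is solvable with one of the two signs.
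\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:undec}]
Choose $k$ such that $2^k$ is at least the size of the input alphabet and $n-1$ divides $2k+4$. Composing with a surjection from $\{0,1\}^k$ onto the input alphabet, we may regard $\Theta$ as having inputs in $\{0,1\}^k$. This does not affect its membership in either class.

Theorem~\ref{theo:inputs} turns $\Theta$ into a problem $\Theta^*$ without inputs on $\F_{2k+5}$. By the Schreier index formula, this group is a subgroup of finite index in $\F_n$, and such an embedding can be computed. Let $\Pi_M$ be $\Theta^*$, viewed as a problem on $\F_n$. Propositions~\ref{prop:returns} and \ref{prop:runs} and Lemma~\ref{lem:subgroup} give the two required implications.
\end{proof}

\section{Final remarks and open problems}

Our constructions use the labels of the generators, and they use a free subgroup. Removing either seems to need new ideas.

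\begin{question}
Do Theorems~\ref{theo:undec} and \ref{theo:sep} hold for LCL problems on regular forests without edge labels?
\end{question}

\begin{question}
Is $\MEAS(\G)\neq\PMP(\G)$ for every finitely generated nonamenable group $\G$?
\end{question}

Theorem~\ref{theo:undec} gives only a lower bound on the logical complexity of the two classes. It also says nothing about the Bernoulli shift alone, since the simulation of inputs depends on the freedom to choose the action.

\begin{question}
What is the exact complexity of $\MEAS(\F_n)$ and $\PMP(\F_n)$? Is it decidable whether an LCL problem on $\F_n$ has a factor of i.i.d.\ solution?
\end{question}

Finally, the problem that witnesses Theorem~\ref{theo:sep} was built for that purpose.

\begin{question}
Is there a Cayley graph and a number of colors for which the proper coloring problem lies in $\PMP\setminus\MEAS$?
\end{question}

\end{document}
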